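# Relative dualizing complexes do not compose, and a local ring can have any number of dualities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer four questions about Grothendieck duality over commutative noetherian rings, all in the negative.

1. Homomorphisms of finite Gorenstein dimension are not closed under composition (Avramov–Foxby, 1997). This fails even for a finite free map followed by a map with invertible relative dualizing complex.
2. A Cohen–Macaulay local ring with more than one semidualizing module need not have an even number of them (Vasconcelos, 1974). Every positive integer occurs in dimension one.
3. The number of semidualizing modules need not be a power of two, even for artinian rings (Sather-Wagstaff, 2007). For these, exactly the number 1 and the positive even numbers occur.
4. The reflexivity relation on semidualizing modules is not transitive. Every finite reflexive relation without nontrivial cycles occurs.

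The examples are explicit and exist over every field.

## 1. Introduction

All rings are commutative and noetherian.

Balmer, Dell'Ambrogio and Sanders [BDS] attach a *relative dualizing object* $\omega_f$ to every coproduct-preserving tensor-exact functor $f^*$ between rigidly-compactly generated categories. When $f_*$ preserves compact objects, they prove that $\mathbb 1\cong\mathsf{hom}(\omega_f,\omega_f)$ [BDS, Theorem 1.7]. They observe that $\omega_f$ can be invertible without that hypothesis [BDS, Remark 1.14]. They also study how dualizing objects on subcategories move along functors, and to what extent they are unique [BDS, §5].

For derived categories of rings, these topics lead to three long-standing problems.

A complex $\kappa\in \mathrm D^b(\operatorname{mod}A)$ is *semidualizing* if the homothety $A\to\operatorname{RHom}_A(\kappa,\kappa)$ is an isomorphism. Equivalently, $\kappa$ is a dualizing object, in the sense of [BDS, Definition 5.1], for some thick subcategory of $\mathrm D^b(\operatorname{mod}A)$ containing $A$. One can take the thick subcategory generated by $A$ and $\kappa$.

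### The composition problem

For a module-finite homomorphism $f\colon A\to B$, we have $\omega_f=\operatorname{RHom}_A(B,A)$. This complex is semidualizing over $B$ exactly when $B$ has finite Gorenstein dimension (G-dimension) over $A$. One then says that $f$ has *finite G-dimension*, or is *G-perfect*. Avramov and Foxby [AF] developed duality theory for such maps, and Avramov, Iyengar and Lipman [AIL] extended it to schemes.

Avramov and Foxby asked whether a composite $g\circ f$ of local homomorphisms of finite G-dimension has finite G-dimension [AF, (4.8)]. They proved that it does if $g$ has finite flat dimension, and also if $\omega_f$ is invertible. Sather-Wagstaff [SW2] weakened the first hypothesis to finite complete intersection dimension.

We show that the answer is negative even when both hypotheses of Avramov and Foxby hold, but in the opposite order.

**Theorem A.** *Over every field $k$ there are inclusions $Q\xrightarrow{f}R\xrightarrow{g}S$ of local $k$-algebras, of vector space dimensions $10$, $100$ and $1000$, such that:*

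1. *$R$ is free over $Q$;*
2. *$S$ has G-dimension zero over $R$, and $\omega_g\cong S$;*
3. *$\operatorname{Ext}^i_Q(S,Q)\neq0$ for all $i>0$.*

*Thus $f$ and $g$ have finite G-dimension, but $\omega_{g\circ f}$ is unbounded and $g\circ f$ has infinite G-dimension.*

### The counting problem

Let $\mathfrak S(A)$ be the set of isomorphism classes of semidualizing modules over a local ring $A$. If $A$ is Cohen–Macaulay, every semidualizing complex is a shift of such a module; see [CSW, Remark (2)].

Vasconcelos [V, p. 97] asked two questions about Cohen–Macaulay local rings. Is $\mathfrak S(A)$ finite? Is its cardinality even when it exceeds one?

Finiteness was proved by Christensen and Sather-Wagstaff [CSW] in equal characteristic, and by Nasseh and Sather-Wagstaff [NSW] in general. The parity question has a positive answer when $A$ has a canonical module; see [C, (3.7), (8.6)] and [CSW, Remark (2)]. Sather-Wagstaff asked whether $|\mathfrak S(A)|$ is always a power of two [SW1, Question 4.13]. To my knowledge it is so in every example computed until now; see for instance [SW1, SSS].

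**Theorem B.** *Let $k$ be a field and $m\geq1$ an integer.*

1. *There is an artinian local $k$-algebra with exactly $2m$ semidualizing modules.*
2. *There is a one-dimensional Cohen–Macaulay local $k$-algebra with exactly $m$ semidualizing modules.*

With the results just quoted, this determines all possible values of $|\mathfrak S(A)|$. For Cohen–Macaulay local rings with a canonical module they are $1,2,4,6,8,\dots$. For arbitrary Cohen–Macaulay local rings they are all positive integers.

### The comparison problem

For semidualizing modules $C$ and $C'$, write $C\preceq C'$ if $C$ is totally $C'$-reflexive. This means that $C^\dagger=\operatorname{RHom}(C,C')$ is concentrated in degree zero and the biduality map $C\to \operatorname{RHom}(C^\dagger,C')$ is an isomorphism.

This "reflexivity ordering" is studied in [G, SW3]. It was not known to be transitive, and transitivity appears as a hypothesis in [SW3].

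**Theorem C.** *Let $\to$ be a binary relation on $\{1,\dots,m\}$. The following are equivalent.*

1. *The relation is reflexive and has no directed cycles other than loops.*
2. *Some local ring has pairwise non-isomorphic semidualizing modules $C_1,\dots,C_m$ such that $C_i\preceq C_j$ if and only if $i\to j$.*

*The ring can be taken to be finite-dimensional over any given field. In particular, $\preceq$ is not transitive.*

### Method and credits

Jorgensen and Şega [JS] found an acyclic complex of finite free modules over an artinian local ring whose dual is not acyclic. Hughes, Jorgensen and Şega [HJS, 2.4] found a periodic one, given by a $2\times2$ matrix over a ring with Hilbert series $1+5t+4t^2$; see also [L]. Section 3 gives a variant of their example that also has an exact zero divisor, which we need for Theorem B.

The main new step, in Section 4, is to tensor copies of this complex and its dual *as $\mathbb Z/2$-graded complexes*, as one does with matrix factorizations. The ranks stay finite, and the product is acyclic as soon as one factor is. We obtain modules that are Tor-independent of all but one of $2^n$ given relative dualizing modules. This proves Theorem A.

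Adjoining these modules as a square-zero ideal removes semidualizing modules one at a time. Section 6 shows that no unexpected ones appear. Odd numbers then come from the construction of Ferrand and Raynaud [FR].

All the examples are non-reduced. We make no claim about the same questions for reduced rings.

## 2. Conventions and quoted results

Fix a field $k$. Write $\otimes=\otimes_k$ and $(-)^\vee=\operatorname{Hom}_k(-,k)$. A *finite local algebra* is a finite-dimensional local $k$-algebra $B$ with residue field $k$. Its canonical module is $\omega_B=B^\vee$. We write $B\ltimes N$ for the trivial extension, in which $N^2=0$, and $\mu(N)$ for the minimal number of generators of $N$.

For a complex $T$ of finite free modules over a finite local algebra $B$,
$$\operatorname{Hom}_B(T,B)\cong(\omega_B\otimes_BT)^\vee. \tag{2.1}$$

A module is *totally reflexive* (has G-dimension zero) if it is the cokernel of a differential in an acyclic complex of finite free modules whose dual is also acyclic. If a finite $B$-module $N$ has finite G-dimension, then $\operatorname{Ext}^i_B(N,B)=0$ for $i\gg0$.

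A semidualizing module $C$ over a local ring is faithful and indecomposable, and every regular element of the ring is regular on $C$. Over a finite local algebra $B$, the module $C^\vee$ is also semidualizing. Dualizing the homothety gives
$$C\otimes^{\mathrm L}_BC^\vee\cong\omega_B. \tag{2.2}$$
If $B$ and $C$ are graded, this isomorphism preserves degrees.

We use two published results about $\mathfrak S$.

**(F1)** If $A$ is a Cohen–Macaulay local ring containing a field, then $\mathfrak S(A)$ is finite [CSW, Theorem (1)].

**(F2)** If $A\to A'$ is a local homomorphism of finite flat dimension, then $A'\otimes_A-$ induces an injection $\mathfrak S(A)\to\mathfrak S(A')$. This is due to Christensen and to Frankild and Sather-Wagstaff; see [CSW, Fact (3)].

For standard facts on canonical modules we refer to [BH, §3.3].

## 3. A ten-dimensional algebra

Let $Q$ be the commutative graded $k$-algebra with basis $1$ in degree $0$, basis $a,b,c,d,z$ in degree $1$, and basis $za,zb,zc,zd$ in degree $2$. It is zero in higher degrees. The remaining products of elements of degree one are
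$$z^2=ab=ac=bd=cd=0,$$
$$a^2=d^2=-bc=zb,\qquad ad=zc,\qquad b^2=zd,\qquad c^2=za.$$
Associativity is automatic, since every product of three elements of positive degree is zero.

The Hilbert series of $Q$ is $(1+t)(1+4t)$. Its socle is its degree two part, so $\mu(\omega_Q)=4$. Moreover $Q$ is free over $k[z]/(z^2)$ with basis $1,a,b,c,d$, and $Q/zQ\cong k\ltimes k^4$.

Put
$$X=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad Y=X^{\mathsf T}.$$
The relations give $X^2=0$, and hence $Y^2=0$.

**Lemma 3.1.** *On $Q^2$ we have $\ker X=\operatorname{im}X$ and $\ker Y\neq\operatorname{im}Y$.*

*Proof.* Since $\dim_kQ^2=20$, a square-zero operator on $Q^2$ is exact if and only if it has rank $10$. Both $X$ and $Y$ have rank $2$ in degree zero and vanish in degree two.

Their images on the degree one part are spanned by the products of their columns with $a,b,c,d,z$. These products are listed below. An entry $(p,q)$ in the body of the table stands for $(zp,zq)$.

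| column | $\cdot\,a$ | $\cdot\,b$ | $\cdot\,c$ | $\cdot\,d$ | $\cdot\,z$ |
|---|---|---|---|---|---|
| $(a,c)$ of $X$ | $(b,0)$ | $(0,-b)$ | $(0,a)$ | $(c,0)$ | $(a,c)$ |
| $(b,d)$ of $X$ | $(0,c)$ | $(d,0)$ | $(-b,0)$ | $(0,b)$ | $(b,d)$ |
| $(a,b)$ of $Y$ | $(b,0)$ | $(0,d)$ | $(0,-b)$ | $(c,0)$ | $(a,b)$ |
| $(c,d)$ of $Y$ | $(0,c)$ | $(-b,0)$ | $(a,0)$ | $(0,b)$ | $(c,d)$ |

The first two rows span the whole eight-dimensional degree two part, so $X$ has rank $10$. The last two rows lie in $\langle a,b,c\rangle\oplus\langle b,c,d\rangle$, so $Y$ has rank at most $8$. ∎

Let $U$ and $V$ be the $\mathbb Z/2$-graded complexes with $Q^2$ in each parity, and with both differentials equal to $X$ and to $Y$ respectively. By Lemma 3.1 and (2.1):

**(3.2)** *The complexes $U$ and $\omega_Q\otimes_QV$ are acyclic. The complexes $V$ and $\omega_Q\otimes_QU$ have nonzero homology in both parities.*

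## 4. Modules that detect a single duality

Fix $n\geq1$, and put $[n]=\{1,\dots,n\}$ and $R=Q^{\otimes n}$. For $I\subseteq[n]$, let $I^c$ be its complement and let $Q_I\subseteq R$ be the tensor product of the factors indexed by $I$. Define
$$W_I=\bigotimes_{i=1}^n\begin{cases}\omega_Q&i\in I,\\ Q&i\notin I.\end{cases}$$
Thus $W_I=\omega_{Q_I}\otimes_{Q_I}R$. It is the relative dualizing module of $Q_{I^c}\to R$.

We have $W_I^\vee\cong W_{I^c}$ and $\mu(W_I)=4^{|I|}$. The module $W_I$ is free over the $i$-th factor if and only if $i\notin I$, so the $W_I$ are pairwise non-isomorphic.

For $I\subseteq L\subseteq[n]$ we have $W_I\otimes_RW_{L\setminus I}=W_L$. This gives a map
$$\theta_N\colon W_{L\setminus I}\otimes_RN\longrightarrow\operatorname{RHom}_R(W_I,W_L\otimes_RN),$$
natural in the $R$-module $N$. By the Künneth formula and the isomorphism $Q\cong\operatorname{RHom}_Q(\omega_Q,\omega_Q)$, the map $\theta_R$ is an isomorphism. Taking $L=I$ shows that $W_I$ is semidualizing.

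For $J\subseteq[n]$, form the following tensor product over $k$ of $\mathbb Z/2$-graded complexes, with the usual signs:
$$T_J=\bigotimes_{i=1}^n\begin{cases}U&i\in J,\\ V&i\notin J.\end{cases}$$
It consists of *finite* free $R$-modules. We regard it as a $2$-periodic complex indexed by $\mathbb Z$.

**Lemma 4.1.** *The complex $W_I\otimes_RT_J$ is acyclic if $I\neq J$. If $I=J$, it has nonzero homology in every degree.*

*Proof.* This complex is the $\mathbb Z/2$-graded tensor product over $k$ of $n$ complexes. By the Künneth formula, its homology is the tensor product of their homologies.

An index $i\in J\setminus I$ contributes the acyclic factor $U$. An index $i\in I\setminus J$ contributes the acyclic factor $\omega_Q\otimes_QV$. If $I=J$, every factor is $\omega_Q\otimes_QU$ or $V$, and has homology in both parities. ∎

Let $J\neq\varnothing$. Taking $I=\varnothing$ shows that $T_J$ is acyclic. Define
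$$M_J=\operatorname{coker}\big((T_J)_1\to(T_J)_0\big).$$

**Proposition 4.2.** *Let $I,J,L\subseteq[n]$ with $J\neq\varnothing$.*

(a) *If $I\neq J$, then $\operatorname{Tor}^R_i(W_I,M_J)=0$ for all $i>0$. If $I=J$, these modules are nonzero for all $i>0$.*

(b) *If $I\neq J$, then $M_J$ is totally reflexive over $Q_I$. If $I=J$, then $\operatorname{Ext}^i_{Q_I}(M_J,Q_I)\neq0$ for all $i>0$.*

(c) *Suppose $I\subseteq L$ and $L\neq J$. If $L\setminus I\neq J$, then $\theta_{M_J}$ is an isomorphism. If $L\setminus I=J$, then $\operatorname{Ext}^i_R(W_I,W_L\otimes_RM_J)\neq0$ for all $i>0$.*

*Proof.* Write $T=T_J$. The truncation $T_{\geq0}$ is a free resolution of $M_J$, so (a) follows from Lemma 4.1.

The complex $T$ is also an acyclic complex of finite free $Q_I$-modules. By (2.1),
$$\operatorname{Hom}_{Q_I}(T,Q_I)\cong(W_I\otimes_RT)^\vee.$$
So (b) follows from Lemma 4.1 as well.

For (c), the complex $W_L\otimes_RT$ is acyclic because $L\ne J$. Hence there is an exact sequence
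$$0\to W_L\otimes_RM_J\to W_L\otimes_RT_{-1}\to W_L\otimes_RT_{-2}\to\cdots.$$
Since $\theta_R$ is an isomorphism, this is a resolution by $\operatorname{Hom}_R(W_I,-)$-acyclic modules. Therefore $\operatorname{RHom}_R(W_I,W_L\otimes_RM_J)$ is computed, via $\theta$, by the complex
$$W_{L\setminus I}\otimes_RT_{-1}\to W_{L\setminus I}\otimes_RT_{-2}\to\cdots,$$
starting in cohomological degree zero.

Now apply Lemma 4.1. If $L\setminus I\neq J$, this complex is a resolution of $W_{L\setminus I}\otimes_RM_J$. If $L\setminus I=J$, its cohomology in degree $i>0$ is $H_{-1-i}(W_J\otimes_RT)\neq0$. ∎

## 5. Proof of Theorem A

Take $n=2$. Let $f\colon Q\to R=Q\otimes Q$ be the inclusion of the first factor, so that $R$ is free over $Q$. Put $M=M_{\{1\}}$. By Proposition 4.2(b), $M$ is totally reflexive over $R$, while
$$\operatorname{Ext}^i_Q(M,Q)\neq0\qquad\text{for all } i>0.$$

The dual $M^*=\operatorname{Hom}_R(M,R)$ is also totally reflexive over $R$. Define a commutative graded $R$-algebra, concentrated in degrees $0,1,2$, by
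$$S=R\oplus(M\oplus M^*)\oplus R\varepsilon,\qquad (u,\varphi)(u',\varphi')=\big(\varphi(u')+\varphi'(u)\big)\varepsilon.$$
It is a finite local algebra, and it is totally reflexive as an $R$-module.

Let $\lambda\colon S\to R$ take the coefficient of $\varepsilon$. Consider the $S$-linear map
$$S\to\operatorname{Hom}_R(S,R),\qquad s\mapsto\lambda(s\cdot-).$$
It is bijective on each of the three graded pieces; on the middle one this is because $M$ is reflexive. Since also $\operatorname{Ext}^{>0}_R(S,R)=0$, we get $\omega_g\cong S$.

As a $Q$-module, $S$ has $M$ as a direct summand. Hence $\operatorname{Ext}^i_Q(S,Q)\neq0$ for all $i>0$.

It remains to count dimensions. The complex $T_{\{1\}}=U\otimes V$ has dimension $800$ in each parity. Interchanging the two parities of $V$ commutes with the differential, so the two differentials have equal rank. By acyclicity this rank is $400$. The same holds for the $R$-dual complex. Thus $\dim_kM=\dim_kM^*=400$ and $\dim_kS=1000$. ∎

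## 6. Two classification results

In this section only, assume that $k$ is algebraically closed and that $k^\times$ contains a free abelian group of infinite rank. Every field has an extension with these properties.

The first lemma is a case of the familiar principle that rigid modules are gradable.

**Lemma 6.1.** *Let $B$ be a $\mathbb Z^r$-graded finite local algebra. Every semidualizing $B$-module $C$ admits a compatible $\mathbb Z^r$-grading.*

*Proof.* Choose multiplicatively independent $\tau_1,\dots,\tau_r\in k^\times$. Let $\alpha$ be the automorphism of $B$ that acts on $B_v$ by $\tau^v=\prod\tau_i^{v_i}$.

Twisting by $\alpha$ permutes $\mathfrak S(B)$, which is finite by (F1). After replacing $\tau$ by a power, we may assume that $\alpha$ fixes the class of $C$. So there is a $k$-linear bijection $h\colon C\to C$ with $h(su)=\alpha(s)h(u)$.

Let $C(\lambda)$ be the generalized eigenspaces of $h$. For $s\in B_v$ we have
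$$(h-\tau^v\lambda)(su)=\tau^vs\,(h-\lambda)u,$$
so $B_vC(\lambda)\subseteq C(\tau^v\lambda)$. Since $C$ is indecomposable, all eigenvalues lie in a single coset $\lambda_0\tau^{\mathbb Z^r}$. Put $C_v=C(\lambda_0\tau^v)$. ∎

**Proposition 6.2.** *Every semidualizing module over $R=Q^{\otimes n}$ is isomorphic to some $W_I$.*

*Proof.* Give $R$ its $\mathbb Z^n$-grading, and write $|v|=\sum v_i$. For a finite graded module $N$, let $H_N\in\mathbb Z[t_1^{\pm1},\dots,t_n^{\pm1}]$ be its Hilbert series and $\beta_{i,v}(N)$ its graded Betti numbers. Then
$$H_N/H_R=\sum_{i,v}(-1)^i\beta_{i,v}(N)\,t^v. \tag{6.1}$$
Call $N$ *linear* if there is an integer $e$ such that $\beta_{i,v}(N)=0$ unless $|v|=i+e$. For a linear module there is no cancellation in (6.1).

*Step 1: $\omega_R$ is linear.* Since $\omega_R=\omega_Q^{\otimes n}$, it suffices to treat $\omega_Q$. Put $\bar Q=Q/zQ=k\ltimes k^4$.

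Both $Q$ and $\omega_Q$ are free over $k[z]/(z^2)$. Hence $\operatorname{Tor}^Q_{>0}(\bar Q,\omega_Q)=0$, and $\omega_Q/z\omega_Q\cong(zQ)^\vee$ is a shift of $\omega_{\bar Q}$. So the minimal resolution of $\omega_Q$ reduces modulo $z$ to that of $\omega_{\bar Q}$, up to a shift.

The module $\omega_{\bar Q}$ is generated in degree $-1$. Its first syzygy is a sum of copies of $k$ in degree $0$, and the first syzygy of $k$ over $\bar Q$ is $k(-1)^4$. Thus the resolution is linear.

*Step 2: the Hilbert series.* Let $C$ be semidualizing, and grade it by Lemma 6.1. By (2.2), the tensor product of the minimal resolutions of $C$ and $C^\vee$ is the minimal resolution of $\omega_R$. Hence $C$ and $C^\vee$ are both linear, and (6.1) gives
$$H_C(t)H_C(t^{-1})=H_R(t)H_R(t^{-1})=\prod_{i=1}^nt_i^{-2}(1+t_i)^2(1+4t_i)(4+t_i).$$

The Laurent polynomial ring is a unique factorization domain. The elements $1+t_i$, $1+4t_i$ and $4+t_i$ are pairwise non-associate primes in it. Up to units, the involution $t\mapsto t^{-1}$ fixes $1+t_i$ and exchanges $1+4t_i$ with $4+t_i$. So $H_C$ contains $1+t_i$ once, and exactly one of $1+4t_i$ and $4+t_i$.

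Consequently there are $I\subseteq[n]$ and $v,w\in\mathbb Z^n$ with
$$\frac{H_C}{H_R}=t^v\prod_{i\in I}\frac{4+t_i}{1+4t_i},\qquad \frac{H_{C^\vee}}{H_R}=t^w\prod_{i\notin I}\frac{4+t_i}{1+4t_i}.$$

*Step 3: the module.* There is no cancellation in (6.1) for $C$. So for each $j\notin I$, all generators of all terms of the minimal resolution of $C$ have $j$-th degree $v_j$. The matrix entries of the differentials therefore lie in $Q_I$. Thus $C\cong E\otimes Q_{I^c}$ for some $Q_I$-module $E$.

In the same way $C^\vee\cong Q_I\otimes E'$ for some $Q_{I^c}$-module $E'$, so $C^\vee$ is free over $Q_I$. But $C^\vee\cong E^\vee\otimes Q_{I^c}^\vee$, so $E^\vee$ is free over $Q_I$. It has rank one because $C$ is indecomposable. Hence $E\cong\omega_{Q_I}$ and $C\cong W_I$. ∎

Now let $B$ be any finite local algebra, $N$ a nonzero finite $B$-module, and $S=B\ltimes N$. Call an $S$-module *induced* if it is isomorphic to $S\otimes_BE$, where $E$ is semidualizing over $B$ and $\operatorname{Tor}^B_{>0}(N,E)=0$.

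**Proposition 6.3.** *If $C$ is a semidualizing $S$-module, then $C$ or $C^\vee$ is induced.*

*Proof.* Grade $S$ with $B$ in weight $0$ and $N$ in weight $1$. By Lemma 6.1, grade $C$ with lowest weight $0$. Let $p$ be its highest weight.

A tensor product of nonzero finite $B$-modules is nonzero, so $C\otimes_SC^\vee$ has lowest weight $-p$. By (2.2) this module is $\omega_S$, which has weights $-1$ and $0$. Hence $p=1$.

Let $C'$ be $C^\vee$ with its weights raised by one. Then $C$, $C'$ and the homology of $C\otimes_S^{\mathrm L}C'$ all lie in weights $0$ and $1$. Write $C_0$ and $C'_0$ for the weight zero parts. In the derived category of graded $S$-modules, form exact triangles
$$S\otimes_B^{\mathrm L}C_0\to C\to K\to,\qquad S\otimes_B^{\mathrm L}C'_0\to C'\to K'\to.$$
In each triangle the first two terms lie in weights $0$ and $1$, and the first map is a quasi-isomorphism in weight $0$. So the homology of $K$ and of $K'$ lies in weight $1$.

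Consider the maps
$$C\otimes^{\mathrm L}_SC'\longrightarrow K\otimes^{\mathrm L}_SC'\longrightarrow K\otimes^{\mathrm L}_SK'.$$
Their fibres are $C_0\otimes^{\mathrm L}_BC'$ and $K\otimes^{\mathrm L}_BC'_0$, and neither has homology in weight $2$. Therefore $K\otimes^{\mathrm L}_SK'$ has no homology in weight $2$.

Suppose that $K$ and $K'$ are both nonzero. Let $H$ and $H'$ be their nonzero homology modules of lowest homological degree. Then $H\otimes_SH'$ is the lowest homology module of $K\otimes^{\mathrm L}_SK'$. It is nonzero by Nakayama's lemma, and it lies in weight $2$. This is a contradiction.

After interchanging $C$ and $C'$ if necessary, we have $K=0$. Then $C\cong S\otimes^{\mathrm L}_BC_0$, so $\operatorname{Tor}^B_{>0}(N,C_0)=0$. Taking the weight zero part of
$$S\cong\operatorname{RHom}_S(C,C)\cong\operatorname{RHom}_B(C_0,C)$$
shows that $C_0$ is semidualizing over $B$. ∎

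## 7. The artinian examples

The field $k$ is again arbitrary. Let $\Phi$ be **any** family of subsets of $[n]$ with $\varnothing\in\Phi$. Put
$$M_\Phi=R\oplus\bigoplus_{J\notin\Phi}M_J.$$

**Lemma 7.1.** *Let $A$ be a noetherian $R$-algebra which, as an $R$-module, is a possibly infinite direct sum of copies of $R$ and of $M_\Phi$. For $I\in\Phi$ put $W_I^A=A\otimes_RW_I$. If $I\subseteq L$ and all of $I$, $L$, $L\setminus I$ lie in $\Phi$, then the natural map*
$$W^A_{L\setminus I}\to\operatorname{RHom}_A(W^A_I,W^A_L)$$
*is an isomorphism. In particular, $W_I^A$ is semidualizing for every $I\in\Phi$.*

*Proof.* By Proposition 4.2(a), $W^A_I\cong A\otimes^{\mathrm L}_RW_I$ for $I\in\Phi$. Hence for all $I,L\in\Phi$,
$$\operatorname{RHom}_A(W^A_I,W^A_L)\cong\operatorname{RHom}_R(W_I,W_L\otimes_RA). \tag{7.1}$$
Under this identification the map in the lemma is $\theta_A$. It is an isomorphism by Proposition 4.2(c), because $\operatorname{Ext}_R(W_I,-)$ commutes with direct sums. For the last assertion take $L=I$. ∎

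Let $F=k[e_1,e_2]/(e_1,e_2)^2$, and let $F$ act on $k^3$ through its residue field. Define
$$B=R\otimes F,\qquad N=M_\Phi\otimes k^3,\qquad S_\Phi=B\ltimes N.$$
As an $R$-module, $S_\Phi\cong R^3\oplus M_\Phi^3$. By Lemma 7.1, the module $C_I=S_\Phi\otimes_RW_I$ is semidualizing for each $I\in\Phi$.

**Theorem 7.2.** *The modules $C_I$ and $C_I^\vee$, for $I\in\Phi$, are pairwise non-isomorphic, and every semidualizing $S_\Phi$-module is isomorphic to one of them. Thus $|\mathfrak S(S_\Phi)|=2|\Phi|$.*

*Proof. The modules are distinct.* Base change along the retraction $S_\Phi\to R$ sends $C_I$ to $W_I$. So the $C_I$ are pairwise non-isomorphic, and hence so are the $C_I^\vee$.

The socle of $B$ is $\operatorname{soc}R\otimes\langle e_1,e_2\rangle$, and it annihilates $N$. Therefore $\operatorname{soc}S_\Phi=\operatorname{soc}B\oplus\operatorname{soc}N$, and
$$\mu(\omega_{S_\Phi})=2\cdot4^n+3\dim_k\operatorname{soc}M_\Phi\equiv2\pmod 3.$$
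We have $\mu(C_I)=4^{|I|}\equiv1\pmod 3$. By (2.2), $\mu(C_I)\mu(C_I^\vee)=\mu(\omega_{S_\Phi})$, so $\mu(C_I^\vee)\equiv2\pmod3$. Hence no $C_I$ is isomorphic to any $C_J^\vee$.

*There are no others.* It suffices to show that $|\mathfrak S(S_\Phi)|\leq2|\Phi|$. The construction commutes with extension of $k$, so by (F2) we may assume that $k$ is as in Section 6.

Since $B=R\ltimes R^2$, Propositions 6.2 and 6.3 show that every semidualizing $B$-module has the form $W_I\otimes F$ or $W_I\otimes\omega_F$. For $E\in\{F,\omega_F\}$, the Künneth formula gives
$$\operatorname{Tor}^B_*(N,W_I\otimes E)\cong\operatorname{Tor}^R_*(M_\Phi,W_I)\otimes\operatorname{Tor}^F_*(k^3,E).$$
If $E=\omega_F$, this is nonzero in degree one, because $\omega_F$ is not free. If $E=F$, then by Proposition 4.2(a) it vanishes in positive degrees exactly when $I\in\Phi$.

So the induced $S_\Phi$-modules are exactly the $C_I$ with $I\in\Phi$. Proposition 6.3 completes the proof. ∎

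**Proof of Theorem B(1).** Choose $n\geq 1$ with $2^n\geq m$ and a family $\Phi\ni\varnothing$ with $m$ members. Apply Theorem 7.2. ∎

**Proof of Theorem C.** (2)⇒(1). Reflexivity is clear. To exclude cycles we use the known fact (compare [G]) that
$$C\preceq C'\ \text{ and }\ C\not\cong C'\quad\Longrightarrow\quad\mu(C)<\mu(C'). \tag{7.2}$$

Here is a proof, over a local ring $A$ with residue field $\ell$. Put $C^\dagger=\operatorname{Hom}_A(C,C')$, and let $Z$ be the cone of the evaluation map $C\otimes^{\mathrm L}_AC^\dagger\to C'$. By adjunction and biduality, $\operatorname{RHom}_A(-,C')$ turns the evaluation map into a map
$$\operatorname{RHom}_A(C',C')\to\operatorname{RHom}_A(C,C)$$
that preserves the identity. Both sides are $A$, so $\operatorname{RHom}_A(Z,C')=0$.

It follows that $\operatorname{RHom}_A(\ell\otimes_A^{\mathrm L}Z,C')=0$. The complex $\ell\otimes^{\mathrm L}_AZ$ is a sum of shifts of $\ell$, and $\operatorname{RHom}_A(\ell,C')\neq0$. Hence $\ell\otimes_A^{\mathrm L}Z=0$, and $Z=0$ by Nakayama's lemma.

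So $C'\cong C\otimes_AC^\dagger$ and $\mu(C')=\mu(C)\mu(C^\dagger)$. If $C^\dagger$ is cyclic, then it is isomorphic to $A$, because $C'$ is faithful. In that case $C\cong C'$. This proves (7.2).

(1)⇒(2). We first show that for $I\subseteq L$, both in $\Phi$,
$$C_I\preceq C_L\iff L\setminus I\in\Phi. \tag{7.3}$$
Suppose $L\setminus I\in\Phi$. By Lemma 7.1, the pairing $C_I\otimes_{S_\Phi}C_{L\setminus I}\to C_L$ identifies each of $C_I$ and $C_{L\setminus I}$ with the derived $C_L$-dual of the other. Hence $C_I\preceq C_L$.

Suppose $L\setminus I\notin\Phi$. Then $M_{L\setminus I}$ is an $R$-module summand of $S_\Phi$. By (7.1) and Proposition 4.2(c), $\operatorname{Ext}^i_{S_\Phi}(C_I,C_L)\neq0$ for all $i>0$. This proves (7.3).

Since the given relation has no nontrivial cycles, we can renumber so that $i\to j$ implies $i\leq j$. Take $n=m$ and
$$\Phi=\{\varnothing,[1],\dots,[m]\}\ \cup\ \big\{[j]\setminus[i]\ :\ 1\leq i<j\leq m,\ i\to j\big\}.$$
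Consider the modules $C_{[1]},\dots,C_{[m]}$ over $S_\Phi$.

For $i<j$, the set $[j]\setminus[i]$ is nonempty, does not contain $1$, and determines the pair $(i,j)$. So it lies in $\Phi$ exactly when $i\to j$. By (7.3), this is exactly when $C_{[i]}\preceq C_{[j]}$. For $i>j$ we have $\mu(C_{[i]})=4^i>4^j=\mu(C_{[j]})$, so $C_{[i]}\not\preceq C_{[j]}$ by (7.2). ∎

## 8. Dimension one: proof of Theorem B(2)

We lift $S_\Phi$ to a one-dimensional ring in such a way that the modules $C_I$ lift and the modules $C_I^\vee$ do not. The next lemma is the construction of Ferrand and Raynaud [FR], written over an arbitrary field.

**Lemma 8.1.** *There are a one-dimensional noetherian local domain $(D,\mathfrak n)$ containing $k$ and an element $0\neq x\in\mathfrak n$ such that $D/xD\cong F$, $\mathfrak n/x\mathfrak n\cong k^3$ as $F$-modules, and $D$ has no canonical module.*

*Proof.* The field $k((x))$ has infinite transcendence degree over $k$ [MS]. Choose $y_1,y_2\in k[[x]]$ algebraically independent over $k(x)$. Define a $k(x)$-algebra homomorphism
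$$\psi\colon k(x,y_1,y_2)\to F((x)),\qquad \psi(u)=u+\frac{\partial u}{\partial y_1}e_1+\frac{\partial u}{\partial y_2}e_2,$$
and put $D=\psi^{-1}(F[[x]])$.

We have $x^rD=\psi^{-1}(x^rF[[x]])$, so the map $D/x^rD\to F[[x]]/(x^r)$ is injective. Choose $p_i\in k[x]$ with $y_i\equiv p_i\pmod{x^r}$. Then $y_i-p_i$ lies in $D$ and maps to $e_i$ modulo $x^r$. Hence
$$D/x^rD\cong F[[x]]/(x^r)\qquad\text{for all } r\geq 1.$$

If $0\neq u\in D$, then $x^r/u\in D$ for large $r$. So every nonzero ideal contains some $x^rD$, which has finite codimension over $k$. It follows that $D$ is a noetherian local domain of dimension one, that $D[1/x]$ is a field, and that $\widehat D\cong F[[x]]$.

The maximal ideal $\widehat{\mathfrak n}$ of $F[[x]]$ is free over $k[[x]]$ with basis $x,e_1,e_2$, and $\widehat{\mathfrak n}^2=x\widehat{\mathfrak n}$. Thus $\mathfrak n/x\mathfrak n\cong k^3$.

Suppose $D$ had a canonical module $\Omega$. Its completion would be the canonical module $\omega_F[[x]]$ of $F[[x]]$. Since $\Omega[1/x]$ is free over the field $D[1/x]$, the module $\omega_F((x))$ would be free over $F((x))$. This is false, because $\omega_F$ is not free over $F$. ∎

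Define
$$A_\Phi=(R\otimes D)\ltimes(M_\Phi\otimes\mathfrak n).$$
This ring is module-finite and torsion-free over $D$, and it has a nilpotent ideal with quotient $D$. So it is a one-dimensional Cohen–Macaulay local ring, and $x$ is a regular element. By Lemma 8.1, there is an isomorphism of $R$-algebras
$$A_\Phi/xA_\Phi\cong S_\Phi.$$
The ring $A_\Phi$ has no canonical module, since otherwise its Cohen–Macaulay quotient $D$ would have one [BH, Theorem 3.3.7].

**Theorem 8.2.** *The semidualizing $A_\Phi$-modules are exactly the modules $A_\Phi\otimes_RW_I$ with $I\in\Phi$, and these are pairwise non-isomorphic. Thus $|\mathfrak S(A_\Phi)|=|\Phi|$.*

*Proof.* Write $A=A_\Phi$ and $S=S_\Phi$. As an $R$-module, $A$ is a direct sum of copies of $R$ and $M_\Phi$. By Lemma 7.1, $W_I^A$ is semidualizing for $I\in\Phi$. It reduces modulo $x$ to $C_I$, so these modules are pairwise non-isomorphic.

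By (F2), reduction modulo $x$ embeds $\mathfrak S(A)$ in $\mathfrak S(S)$. In view of Theorem 7.2, it remains to show that no $C_I^\vee$ lies in the image.

Suppose that $C$ is semidualizing over $A$ and $C/xC\cong C_I^\vee$ with $I\in\Phi$. Put $\Omega=W_I^A\otimes^{\mathrm L}_AC$. The element $x$ is regular on both factors, so (2.2) gives
$$S\otimes_A^{\mathrm L}\Omega\cong C_I\otimes_S^{\mathrm L}C_I^\vee\cong\omega_S.$$

The long exact sequence for multiplication by $x$ shows that $x$ acts surjectively on $H_i(\Omega)$ for $i>0$, and injectively on $H_0(\Omega)$. By Nakayama's lemma, $\Omega$ is a finite module. The element $x$ is regular on it, and $\Omega/x\Omega\cong\omega_S$.

By Rees's lemma [BH, Lemma 3.1.16],
$$\operatorname{Ext}^i_A(k,\Omega)\cong\operatorname{Ext}^{i-1}_S(k,\omega_S).$$
This is $k$ for $i=1$ and zero otherwise. So $\Omega$ is a canonical module for $A$, a contradiction. ∎

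Taking $|\Phi|=m$ proves Theorem B(2). ∎

For example, take $n=2$ and $\Phi=\{\varnothing,\{2\},\{1,2\}\}$. Then $S_\Phi$ has exactly six semidualizing modules, and $A_\Phi$ has exactly three.
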